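\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{example}[subsubsection]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a^*}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\oX}{\mathring X}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
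\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\setcounter{tocdepth}{2}
\title[Unramified multiplicities on spherical varieties]{Unramified multiplicities on spherical varieties at non-generic parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sakellaridis computed the multiplicity of almost every unramified representation of a split $p$-adic group $G$ in the functions on a spherical variety $X$. We study the remaining parameters.

For $X=H\backslash G$ with $H$ reductive, we prove that the Hecke module of unramified compactly supported functions is Cohen--Macaulay. No condition is imposed on $p$, on the reduction of $X$, on its spherical roots or on its rational Borel orbits. Hence the Hecke eigenspaces have their generic dimension at every smooth point of the spectrum. This fails for some non-reductive $H$. We also prove Sakellaridis' conjecture on geometric endomorphisms, for homogeneous and non-homogeneous $X$.
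\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $G$ be a split connected reductive group over a finite extension $k$ of $\mathbb Q_p$, with a hyperspecial subgroup $K$. Its Hecke algebra is $\cH=\CC[A^*]^W$, where $A^*$ is the dual torus. Let $X$ be a quasi-affine spherical $G$-variety over $k$, with open Borel orbit $\oX$. The object of this paper is the $\cH$-module
\[ M=M_X=C_c^\infty(X)^K. \]

Three invariants describe $M$ generically. The first is the variety $\cA\subset A^*$ of characters admissible for $\oX$, a translate of a subtorus $A_X^*$. It equals $\delta^{-1/2}A_X^*$ when $\oX$ has a Borel-invariant measure, for instance when $X$ is affine and homogeneous. The second is the little Weyl group $W_X$, which acts on $\cA$. The third is the number $h$ of rational Borel orbits in $\oX(k)$. Let $\cB$ be the image of $\cA$ in $A^*/W$, and put $\cZ=\CC[\cA]^{W_X}$.

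\begin{theorem*}[Sakellaridis {\cite[Theorems 1.2.1, 1.3.1]{Sa08}}]
Suppose that $\oX$ has a Borel-invariant measure. Then $M$ is finitely generated and torsion-free over $\CC[\cB]$. For irreducible unramified $\pi$ with parameter in some dense open subset of $\cB$,
\begin{equation}\label{generic}
\dim\Hom_G(C_c^\infty(X),\pi)=h\cdot(\mathcal N_W(\cA):W_X).
\end{equation}
\end{theorem*}

The open subset is not specified, so the theorem cannot be applied to a given $\pi$. Our first aim is to replace it by explicit conditions.

\subsection{Multiplicities}
Let $\pi$ be irreducible and unramified, with parameter $b\in\cB$, and let $\fm\subset\cH$ be the ideal of $b$. Put $e(\pi)=\dim M/\fm M$. This is the dimension of the corresponding Hecke eigenspace of $K$-invariant distributions on $X(k)$. Let $P(X)$ be the stabilizer of $\oX$.

\begin{theorem}\label{thmmult}
Let $X=H\backslash G$ be spherical, with $H$ reductive.
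\begin{enumerate}
\item If $\cB$ is smooth at $b$, then $e(\pi)=h\cdot(\mathcal N_W(\cA):W_X)$.
\item If $\cA/W_X$ is smooth at the points above $b$, then $e(\pi)=h\cdot\dim\cZ/\fm\cZ$.
\item We have $\dim\Hom_G(C_c^\infty(X),\pi)\le e(\pi)$. Equality holds if $\Ind_{P(X)}^G(\chi\delta^{1/2})$ is irreducible for all $\chi\in\cA$ above $b$.
\end{enumerate}
\end{theorem}

For example, if $G$ has connected centre and $\rk X=\rk G$, then $e$ is constant, and \eqref{generic} holds for \emph{every} irreducible unramified principal series. Reductivity cannot be dropped (Example \ref{counter}). When the induced representations are reducible, we obtain only an upper bound for the multiplicity of $\pi$ itself.

\subsection{The Hecke module}
Theorem \ref{thmmult} follows from our main result.

\begin{theorem}\label{thmCM}
If $X=H\backslash G$ is quasi-affine and spherical, the action of $\cH$ on $M$ extends canonically to $\cZ$. If $H$ is reductive, then $M$ is a maximal Cohen--Macaulay $\cZ$-module of rank $h$.
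\end{theorem}

The closest earlier result is the isomorphism $M\simeq\cZ$ of Sakellaridis \cite[Theorem 1.4.1]{Sa13}. It is more explicit than ours, but it requires a good integral model, $h=1$, no spherical roots of type N, and further combinatorial hypotheses. These assumptions are kept by Boisseau \cite{Bo26}, who studies the complementary question of which unramified representations of Arthur type are distinguished.

Beyond that setting, particular spaces have been treated. Aizenbud and Sayag \cite{AS17} reproved a freeness theorem of Hironaka for Hermitian forms, and expected $M$ to be free over a subalgebra of $\cH$ for a large class of spherical spaces. Theorem \ref{thmCM}, Noether normalization and the Quillen--Suslin theorem confirm this for all affine homogeneous spherical varieties of split groups. Corato-Zanarella \cite{CZ23} proved Hironaka's freeness conjecture for symmetric matrices, with $p$ odd. There $\cZ=\cH$, and projective $\cH$-modules are free \cite{Sw78}, so we also obtain the dyadic case:

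\begin{corollary}
For every $p$, the module $M$ of the space of invertible symmetric $n\times n$ matrices is free of rank $|k^\times/k^{\times2}|^n$ over the Hecke algebra of $\GL_n$.
\end{corollary}

\subsection{Endomorphisms}
Suppose that $h=1$. An $\cH$-endomorphism of $M$ is \emph{geometric} if it multiplies the family of functionals attached to $\oX$ by a rational function on $\cA$. Sakellaridis showed that this function lies in $\cZ$, and conjectured that all of $\cZ$ occurs \cite[\S6.3]{Sa08}. For the varieties treated in \cite{Sa13} this follows from $M\simeq\cZ$. Delorme, Harinck and Sakellaridis \cite{DHS21} constructed multipliers on the whole Schwartz space for a class containing the symmetric varieties. We prove the conjecture as stated.

\begin{theorem}\label{thmend}
For every quasi-affine spherical $X$ with $h=1$, homogeneous or not, the $\cH$-algebra of geometric endomorphisms of $M$ is canonically isomorphic to $\cZ$.
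\end{theorem}

\subsection{The method}
We show that $M$ is the image of a free module $\cL$, attached to $\oX$, under $\Tr=\sum_{w\in W_X}w$. This is dual to the formula for spherical functions in \cite{Sa13}, which rests on the method of Casselman and Shalika \cite{CS80}, but our argument needs no Cartan decomposition. We then split the surjection $\Tr$ by a rational function $Q$ with $QM\subset\cL$ and $\Tr Q$ invertible.

Without roots of type T, this is done locally by choosing a dominant parameter, as in Kato's criterion \cite{Ka82}. Without roots of type N, there is a global $Q$ with constant trace; the model here is the constant appearing in \cite[Theorem 7.2.1]{Sa13}. Two families have roots of both types and need a third argument. The classification of reductive spherical subgroups is used only to isolate these families.

\subsection{Some notation}
We write $\fo,\varpi,q$ for the ring of integers, a uniformizer and the order of the residue field. We fix a split model of $G$ over $\fo$ with $K=G(\fo)$, a Borel subgroup $B=AU$ with modular character $\delta$, and the standard Iwahori subgroup $I$. No model of $X$ is used. Groups act on varieties on the right, and $C_c^\infty(Y)$ means $C_c^\infty(Y(k))$. For non-homogeneous $X$ we replace $X(k)$ by the closure of $\oX(k)$, as in \cite[\S6.1]{Sa08}.

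\section{Geometry of spherical varieties}

\subsection{Basic notions}\label{basic}
We refer to \cite{Kn91,Kn95} and \cite[\S\S2--3]{Sa08}. For a $B$-orbit $Y$, let $\cX(Y)$ be the lattice of weights of $B$-eigenfunctions on $Y$, and $\Lambda_Y$ its dual. For $Y=\oX$ we write $\cX(X)$ and $\Lambda_X$, and put $\fa=\cX(X)\otimes\mathbb R$. Let $C\subset\fa$ be the \emph{interior} of the cone spanned by the weights of $k[X]^{(B)}$. A positive coroot vanishes on $\fa$ if it belongs to the Levi subgroup $L(X)$ of $P(X)$, and is positive on $C$ otherwise.

The group $W_X$ acts faithfully on $\fa$ as a reflection group. The cone $C$ lies in its dominant chamber, and the invariant valuations form the antidominant chamber in the dual space. For a simple reflection $s$, let $\check\sigma_s$ be an equation of its mirror which is positive on $C$.

Let $X$ be homogeneous. Its group of $G$-automorphisms embeds in $\Hom(\cX(X),\Gm)$, and the cocharacters of this group span the $W_X$-invariants of $\Lambda_X\otimes\mathbb Q$. If $X$ is also affine, then $C$ meets the span of the spherical roots \cite[Theorem 6.7]{Kn91}. Hence
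\begin{equation}\label{affine}
\textstyle\sum_{w\in W_X}w\eta=0\quad\text{for some }\eta\in C.
\end{equation}

\subsection{Knop's action and the types of roots}
For a simple root $\alpha$, the pair $(Y,\alpha)$ is of type G, U, T or N according as the stabilizer in $P_\alpha$ of a point of $Y$ has as its image in $\PGL_2$ the whole group, a proper subgroup containing a maximal unipotent one, a torus, or the normalizer of a torus. Type T is \emph{split} or \emph{non-split} with the torus.

Knop's action of $W$ is transitive on the orbits of maximal rank, all of which have $k$-points. On these orbits $s_\alpha$ exchanges the two orbits in $YP_\alpha$ in type U, and fixes $Y$ otherwise. The stabilizer of $\oX$ is $W_X\ltimes W_{L(X)}$, and the elements of $W_X$ are shortest in their $W_{L(X)}$-cosets. For $Y$ of maximal rank, type G occurs exactly when $\check\alpha$ vanishes on $\cX(Y)$.

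Let $\beta\in\fa$ be a root of $G$ with $s_\beta\in W_X$. We call it a \emph{root of type} T of $X$ if $\beta\in\cX(X)$, and \emph{of type} N otherwise. If $(w\oX,\alpha)$ is of type T or N, then $w^{-1}\alpha$ is a root of that type.

Here is what we take from the classification \cite{Kr79,Br87,Mi86}; the spherical roots are tabulated in \cite[\S3]{BP15}.

\begin{proposition}\label{list}
Over $\bar k$, let $G$ be semisimple and simply connected, and let $H$ be a connected reductive spherical subgroup of finite index in its normalizer. Suppose that $(G,H)$ is not a direct product, and that $H\backslash G$ has roots of both types T and N. Then $(\mathfrak g,\mathfrak h)$ is $(\mathfrak{sp}_{2l},\mathfrak{gl}_l)$ or $(\mathfrak{so}_{2l+1},\mathfrak{so}_2\oplus\mathfrak{so}_{2l-1})$, with $l\ge2$.
\end{proposition}

Indeed, the non-symmetric pairs in the list, with $H$ connected, have no root of type N. For a symmetric pair, type T occurs only for the long roots of a restricted root system $C_n$ or $BC_n$. Type N then occurs only if the roots $e_i\pm e_j$ have odd multiplicity.

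\subsection{Degenerations}\label{degen}
Let $X$ be homogeneous, and $s\in W_X$ a simple reflection. The boundary degeneration $X_s$ is a quasi-affine homogeneous spherical variety with little Weyl group $\{1,s\}$. It has the same open $B$-orbit as $X$, and its cone contains $C$ \cite[\S\S2.4--2.5]{SV17}.

More precisely, there is a family of $G$-varieties $\mathfrak X\to\mathbb A^1$ with special fibre $X_s$, isomorphic to $X\times\Gm$ over $\Gm$. The open $B$-orbits of the fibres form an open subset $\oX\times\mathbb A^1$. Over $t\ne0$, the two trivializations differ by translation by $\nu(t)$, where $\nu\in\Lambda_X$ has stabilizer $\{1,s\}$ in $W_X$.

\begin{lemma}\label{closed}
Let $X$ be homogeneous with $|W_X|=2$. There is a $B$-orbit $Y$ of maximal rank such that either $Y$ is closed, or $YP_\alpha$ is closed and of type T or N for some simple root $\alpha$.
\end{lemma}

\begin{proof}
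We work over $\bar k$. The connected automorphism group of $X$ is a torus of dimension $\rk X-1$ which preserves every $B$-orbit. Dividing by it, we may assume that $\rk X=1$.

Let $Z$ be a closed $B$-orbit. If it has rank one we are done. Otherwise $A$ fixes a point $z\in Z$. Since $W_X\ne1$, the variety is not horospherical, so $U_\alpha\not\subset G_z$ for some simple $\alpha$. The Lie algebra of $G_z\cap P_\alpha$ is $A$-stable, so its image in $\mathfrak{pgl}_2$ does not contain $\mathfrak u_\alpha$. It does not contain $\mathfrak u_{-\alpha}$ either, since $Z$ is closed in $ZP_\alpha$. Thus the closed set $ZP_\alpha$ is of type T or N, and its open $B$-orbit has rank one.
\end{proof}

\subsection{Local structure}\label{local}
Let $f\in k[X]^{(B)}$ have weight $\lambda$. Let $P=LU_P\supset P(X)$ be the standard parabolic whose Levi roots are those orthogonal to $\lambda$. By the local structure theorem \cite{BLV86}, $X_f=\{f\neq0\}$ is isomorphic to $\Sigma\times U_P$, for a quasi-affine spherical $L$-variety $\Sigma$. The little Weyl group of $\Sigma$ is the stabilizer $W_\lambda$ of $\lambda$ in $W_X$. The $B$-orbits in $X_f\smallsetminus\oX P$ do not have maximal rank \cite[Theorem 2.4.1]{Sa08}.

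\section{Jacquet modules and the open orbit}

\subsection{The Iwahori--Hecke algebra}
For a $B$-stable locally closed $Y\subset X$, let $N(Y)$ be the space of $A(\fo)$-invariants in the normalized Jacquet module of $C_c^\infty(Y)$. This construction is exact. It gives finitely generated modules over $R=\CC[A^*]$. We put $e^{\check\lambda}(\chi)=\chi(\check\lambda(\varpi))^{-1}$, the inverse of the convention of \cite{Sa08}. Thus $e^{\check\alpha}=q^{-1}$ on the trivial representation, for $\alpha$ simple.

The projection $C_c^\infty(X)^I\to N(X)$ is bijective \cite[Theorem 7.9]{BK98}. So the Iwahori--Hecke algebra, which contains $R$ and has centre $R^W=\cH$, acts on $N(X)$. A standard parabolic $P$ gives an idempotent $\epsilon_P$, which acts on $N(Y)$ for every $P$-stable $Y$: represent a class by an $(I\cap P)$-invariant function, and average over $P(\fo)$. Write $\epsilon_\alpha=\epsilon_{P_\alpha}$ and $\epsilon=\epsilon_G$, so that $M=\epsilon N(X)$.

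After inverting the elements $1-e^{\check\gamma}$, put
\[ c_\gamma=\frac{1-q^{-1}e^{\check\gamma}}{1-e^{\check\gamma}},\qquad \tau_\alpha=(1+q^{-1})\epsilon_\alpha-c_\alpha. \]
The $\tau_\alpha$ are the usual intertwiners (see \cite{HKP10}). They are $s_\alpha$-semilinear over $R$, they satisfy the braid relations, and $\tau_\alpha\epsilon_\alpha=c_{-\alpha}\epsilon_\alpha$. If $P$ has Levi subgroup $L$, Macdonald's identity reads
\begin{equation}\label{mac}
\epsilon_P\doteq\sum_{w\in W_L}\tau_w\prod_{\gamma\in\Phi_L^+,\ w\gamma>0}c_\gamma ,
\end{equation}
where $\doteq$ is equality up to a non-zero constant.

\subsection{Results of Sakellaridis}
Let $Y$ have maximal rank. Then $N(Y)$ is free of rank $h$ over the coordinate ring of its support, which is $\cA$ for $Y=\oX$. Let $E_Y$ be its extension to the fraction field, and put $E=E_{\oX}$. Translation by $\theta(\varpi)$ on $(Y/U)(k)$, for $\theta\in\Lambda_Y$, suitably normalized by positive scalars, extends the action to $\CC[\Lambda_Y]$. The module $N(Y)$ is free over this larger ring too.

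We use the following results of \cite[Proposition 4.5.2, Theorems 5.2.1 and 6.1.1]{Sa08}, restated in terms of Jacquet modules. They do not depend on the existence of an invariant measure.

\begin{itemize}
\item[(S1)] Integration over $Y(k)$ against $B$-eigenmeasures continues rationally to an $R$-linear map $S^Y:N(X)\to E_Y$. It factors through $N(\overline Y)$, and is the inclusion on $N(Y)\subset N(\overline Y)$.
\item[(S2)] For $\alpha$ simple, there is an $s_\alpha$-semilinear map $\tau_\alpha:E_Y\to E_{s_\alpha Y}$ with $S^{s_\alpha Y}\tau_\alpha=\tau_\alpha S^Y$. It is zero in type G, and bijective otherwise. In types U and T it is semilinear over $\CC[\Lambda_Y]$.
\item[(S3)] The map $S=S^{\oX}$ is injective on $M$.
\end{itemize}

We identify $M$ with $S(M)\subset E$. Outside type G, put $s_\alpha=\tau_\alpha c_\alpha^{-1}:E_Y\to E_{s_\alpha Y}$. Then
\begin{equation}\label{fe}
s_\alpha S^Y(\phi)=S^{s_\alpha Y}(\phi)\quad\text{whenever }\epsilon_\alpha\phi=\phi.
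\end{equation}

\subsection{The open orbit generates}

\begin{lemma}\label{disc}
Let $\Omega\subset X$ be locally closed and $P_\alpha$-stable. Let $\Omega^0\subset\Omega$ be open and $B$-stable, and suppose that it meets every $P_\alpha$-orbit of $\Omega$. Then $\epsilon_\alpha N(\Omega^0)=\epsilon_\alpha N(\Omega)$.
\end{lemma}

\begin{proof}
Let $x\in\Omega(k)$. In each of the four types, at most two points $gB$ of $P_\alpha/B=\mathbb P^1$ satisfy $xg\notin\Omega^0$. Now $\mathbb P^1(k)$ has $q+1\ge3$ residue discs. Hence $xg(I\cap P_\alpha)\subset\Omega^0$ for some $g\in P_\alpha(\fo)$.

So the points whose $(I\cap P_\alpha)$-orbit lies in $\Omega^0$ form an open set which meets every $P_\alpha(\fo)$-orbit. Every $P_\alpha(\fo)$-invariant element of $C_c^\infty(\Omega)$ is therefore the average of an $(I\cap P_\alpha)$-invariant element of $C_c^\infty(\Omega^0)$.
\end{proof}

\begin{proposition}\label{onto}
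If $X$ is homogeneous, then $M=\epsilon N(\oX)$.
\end{proposition}

\begin{proof}
Let $X_d$ be the union of the $B$-orbits of dimension at least $d$, where $d<\dim X$. Let $\Omega_\alpha$ be the union of the $P_\alpha$-orbits of dimension greater than $d$. Every non-open $B$-orbit is raised by a simple root, so $X_d$ is covered by $X_{d+1}$ and the open subsets $\Omega_\alpha$. Lemma \ref{disc} applies to $\Omega_\alpha\cap X_{d+1}\subset\Omega_\alpha$. As $\epsilon\epsilon_\alpha=\epsilon$, it gives $\epsilon N(X_d)=\epsilon N(X_{d+1})$.
\end{proof}

\subsection{A symmetrization formula}
For $P\supset P(X)$ with Levi subgroup $L$, let $c_L$ be the product of the $c_\gamma$ over $\Phi_L^+\smallsetminus\Phi_{L(X)}$. Put
\[ c=c_G,\qquad \cL=c\cdot N(\oX)\subset E. \]

\begin{proposition}\label{sym}
There is a semilinear action of $W_X$ on $E$ which fixes $M$, and
\[ S(\epsilon_Pg)\doteq\sum_{w\in W_X\cap W_L}w(c_Lg),\qquad g\in N(\oX). \]
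If $X$ has no root of type N, the action is semilinear over $\CC[\Lambda_X]$.
\end{proposition}

\begin{proof}
The inversions of $w\in W_X$ are not roots of $L(X)$. So a reduced word for $w$ leads from $\oX$ back to $\oX$ without steps of type G. Let $w$ act by the composite of the maps $s_\alpha$, which is $\tau_w\prod_{\gamma>0>w\gamma}c_\gamma^{-1}$. This operator fixes $M$ by \eqref{fe}.

Let $g\in N(\oX)$. Then $S^Y(g)=0$ for $Y\ne\oX$. By (S2) and induction on the length, $S^Y(\tau_wg)=0$ unless $Y=w\oX$ and $w$ is shortest in $wW_{L(X)}$. So only $w\in W_X$ contribute when we apply $S$ to \eqref{mac}. The $c_\gamma$ with $\gamma\in\Phi^+_{L(X)}$ are non-zero constants on $\cA$, and the formula follows.

Taking $P=G$ and using the linear independence of field automorphisms, we see that $M$ spans $E$. A semilinear operator is therefore determined by its restriction to $M$, so our operators form a group action. The last assertion follows from (S2).
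\end{proof}

\begin{corollary}\label{trace}
If $X$ is homogeneous, then $M=\Tr\cL$, where $\Tr=\sum_{w\in W_X}w$. In particular $M$ is a $\cZ$-module of rank $h$.
\end{corollary}

Now let $f,\lambda,P$ be as in \S\ref{local}, with $X$ not necessarily homogeneous. Put
\[ M_\lambda=S(\epsilon_PN(X_f)),\qquad c^\lambda=c/c_L,\qquad \textstyle\Tr^\lambda=\sum_{w\in W_X/W_\lambda}w. \]
Up to an unramified twist, $M_\lambda$ is the module $M_\Sigma$ for the group $L$.

\begin{lemma}\label{levi}
We have $M_\lambda\subset E^{W_\lambda}$ and $S(\epsilon N(X_f))=\Tr^\lambda(c^\lambda M_\lambda)$.
\end{lemma}

\begin{proof}
For $g\in N(\oX)$, Proposition \ref{sym} shows that $S(\epsilon_Pg)$ is $W_\lambda$-invariant and that $S(\epsilon g)\doteq\Tr^\lambda(c^\lambda S(\epsilon_Pg))$. Both statements depend only on $\epsilon_Pg$. By Proposition \ref{onto} for $L$, they hold for $g\in N(\oX P)$. They are $\cH$-linear in $g$, and $N(X_f)/N(\oX P)$ has support of dimension less than $\dim\cA$. So they hold for all $g\in N(X_f)$.
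\end{proof}

\section{Comparison of lattices}

In this section $X$ is homogeneous.

\subsection{Divisors}
Let $\cO=\CC[\Lambda_X]$ if $X$ has no root of type N, and $\cO=\CC[\cA]$ otherwise. Then $\cL$ is free over $\cO$, and $W_X$ acts $\cO$-semilinearly on $E$. Choosing a positive real $W_X$-fixed point as origin, we regard $\TT=\operatorname{Spec}\cO$ as a torus, with characters $x^\theta$. Define $\mu:\TT\to\fa$ by
\[ |x^\theta(\chi)|=q^{-\pr\theta{\mu(\chi)}}. \]
A \emph{binomial of direction $\theta$} is a function $1-ux^\theta$, with $u\in\CC^\times$. For $\xi\in\fa$, let $v_\xi$ be the valuation which assigns to a Laurent polynomial the minimum of $\pr\theta\xi$ over its monomials $x^\theta$.

\begin{lemma}\label{interp}
Let $W'\subset W_X$ contain the stabilizer of $\chi\in\TT$, and let $g\in E^{W'}$. Then $g$ is a linear combination of elements $\Tr_{W_X/W'}(ag)$, $a\in\cO^{W'}$, with coefficients in the local ring of $\cO^{W'}$ at $\chi$.
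\end{lemma}

\begin{proof}
Choose $a\in\cO^{W'}$ equal to $1$ on $W'\chi$ and to $0$ on the rest of $W_X\chi$. Put $\Pi(T)=\prod(T-wa)=\sum a_iT^i$, the product being over the non-trivial cosets $wW'$. Then $\sum a_i\Tr_{W_X/W'}(a^ig)=\Pi(a)g$, and $\Pi(a)(\chi)=1$.
\end{proof}

Put $\cM=\cO M$. The pointwise stabilizer $W_D$ of a prime divisor $D\subset\TT$ is trivial or generated by a reflection. Corollary \ref{trace} and Lemma \ref{interp} give
\begin{equation}\label{sum}
\cM_D=\cO_D\sum_{w\in W_X}\Tr_{W_D}(w\cL)_D .
\end{equation}
Let $m(D)$ be the least integer $m$ with $\pi_D^m\cM_D\subset\cL_D$, where $\pi_D$ is an equation of $D$. It vanishes for almost all $D$. By \eqref{sum}, $m(D)\ge0$ if $W_D=1$.

For a simple reflection $s$, define $m_s(D)$ in the same way from $M_s=(1+s)\cL$. The analogue of \eqref{sum} holds for $M_s$ and the group $\{1,s\}$.

\subsection{A simple root of $G$}
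Let $Y$ have maximal rank, and put $O=YP_\alpha$. If $(Y,\alpha)$ is of split type T, let $\theta,\theta'\in\Lambda_Y$ be the orders of vanishing along the two closed $B$-orbits of $O$. Then $\theta+\theta'=\check\alpha$ and $s_\alpha\theta=-\theta'$.

\begin{lemma}\label{edge}
If $\alpha$ raises $Y$ to $Y'$, then $s_\alpha N(Y)=c_\alpha N(Y')$. If $(Y,\alpha)$ is of type T or N, then $Q_\alpha S^Y(\epsilon_\alpha N(O))\subset c_\alpha N(Y)$, where
\[
Q_\alpha=\begin{cases}
c_\alpha&\text{in non-split type T},\\
(1-q^{-1}e^{\check\alpha})\,c_\alpha&\text{in type N},\\
(1-ux^\theta)(1-u'x^{\theta'})/(1-e^{\check\alpha})&\text{in split type T}.
\end{cases}
\]
Here $u,u'$ are positive constants with $uu'x^{\theta+\theta'}=q^{-1}e^{\check\alpha}$.
\end{lemma}

\begin{proof}
\emph{Type U.} For $g\in N(Y')$ we have $S^{Y'}(\tau_\alpha g)=0$, so $S^{Y'}(\epsilon_\alpha g)\doteq c_\alpha g$. By Lemma \ref{disc}, $S^{Y'}(\epsilon_\alpha N(O))=c_\alpha N(Y')$. On the other hand $O=Y\times^BP_\alpha$, so the Iwasawa decomposition gives $S^Y(\epsilon_\alpha N(O))=N(Y)$. Now use \eqref{fe}.

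\emph{Non-split type T.} Here $O(k)=Y(k)$.

\emph{Type N.} The coroot $\check\alpha$ fixes a point $z$ of the closed orbit. It is inverted by an element of $G_z\cap P_\alpha$. So it acts with determinant one on the Lie algebra of $G_z\cap U=G_z\cap U_{P_\alpha}$. By the admissibility condition \cite[\S4.4.1]{Sa08}, $e^{\check\alpha}$ acts by $q$ on $N(O)/N(Y)$, which is the claim.

\emph{Split type T.} Fix $y\in O(k)$. Under $g\mapsto yg$ the two closed orbits correspond to the zeros in $\mathbb P^1$ of two independent linear forms $\ell,\ell'$. Pull a $B$-eigenmeasure on $Y(k)$ back to $P_\alpha$. We find that the volume of $yP_\alpha(\fo)$ is, up to a monomial,
\[ \int_{\fo^2\smallsetminus\varpi\fo^2}\omega(\ell(v))\,\omega'(\ell'(v))\,dv . \]
Here $\omega,\omega'$ are the restrictions along $\theta,\theta'$ of the character defining the measure, times fixed real powers of $|\cdot|$. Thus $q^{-1}\omega(\varpi)=ux^\theta$ and $q^{-1}\omega'(\varpi)=u'x^{\theta'}$. The density has $B$-eigencharacter $\chi^{-1}\delta^{-1/2}$, so the product of these two numbers is $q^{-1}e^{\check\alpha}$.

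By homogeneity, the integral is $1-q^{-1}e^{\check\alpha}$ times the integral over $\fo^2$. The latter is a Tate integral in the coordinates $\ell,\ell'$. It becomes a Laurent polynomial after multiplication by $(1-ux^\theta)(1-u'x^{\theta'})$.
\end{proof}

\subsection{A simple reflection of $W_X$}
We call a product of integral powers of binomials \emph{$s$-plain} if all the directions are positive multiples of $\check\sigma_s$, and $\pr{\check\sigma_s}{\mu(\chi)}<0$ at every zero $\chi$ of the product.

\begin{proposition}\label{rankone}
For each simple reflection $s$ there is a rational function $Q_s$ on $\TT$ with $Q_sM_s\subset\cL$, which is a product of integral powers of binomials whose directions are positive on $C$ and negative on $sC$. Moreover:
\begin{enumerate}
\item if $s$ is not the reflection in a root of type T, then $Q_s$ is $s$-plain;
\item if $X$ has no root of type N, then $v_\xi(Q_s)=v_{s\xi}(Q_s)$ for all $\xi$.
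\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to $W_X=\{1,s\}$.} The varieties $X$ and $X_s$ have the same $E$ and $\cL$. Let $s'$ be the involution of $E$ given by $X_s$. We show that $s'=s$.

Let $g\in N(\oX)$ satisfy $(1+s')(cg)=0$. By Proposition \ref{sym} and (S3), $\epsilon g=0$ on $X_s$. Extend $g$ to the class of $g\otimes1_\fo$ on $\oX\times\mathbb A^1\subset\mathfrak X$. Applying $\epsilon$, we get a $K$-invariant element of $C_c^\infty(\mathfrak X)$ which vanishes on the special fibre, and hence on all nearby fibres. So $\epsilon(x^{n\nu}g)=0$ on $X$ for $n\gg0$. Replace $\nu$ by a multiple, so that $x^\nu\in\CC[\cA]$. Then
\[ \sum_{w\in W_X/\{1,s\}}x^{nw\nu}\,w\big((1+s)(cg)\big)=0\qquad(n\gg0). \]
The $w\nu$ are distinct, so $(1+s)(cg)=0$ by Vandermonde's determinant. Such elements $cg$ span $E$. Hence $s=s'$ and $M_s=M_{X_s}$. In the next two steps we replace $X$ by $X_s$.

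\emph{Step 2: construction of $Q_s$.} Take $Y$ as in Lemma \ref{closed}. Raise it to $\oX$ by simple roots $\alpha_1,\dots,\alpha_n$; all steps are of type U, since $Y$ has maximal rank. Put $w=s_{\alpha_n}\cdots s_{\alpha_1}$ and $\gamma_j=s_{\alpha_n}\cdots s_{\alpha_{j+1}}\alpha_j$. In the second case of Lemma \ref{closed}, put $\beta=w\alpha$. Each step raises the dimension, so the words for $w$ and $ws_\alpha$ are reduced. Thus the $\gamma_j$ and $\beta$ are distinct positive roots, none of them in $L(X)$. Let $\Gamma$ be the set of remaining roots in $\Phi^+\smallsetminus\Phi_{L(X)}$.

By Lemma \ref{edge}, $wN(Y)=\prod_jc_{\gamma_j}\cdot N(\oX)$. An element $\phi\in M$ has compact support on the closed set $Y$, respectively $YP_\alpha$, and $S(\phi)=wS^Y(\phi)$. So $Q_sM\subset\cL$ for
\[ Q_s=\prod_{\gamma\in\Gamma}c_\gamma,\qquad\text{respectively}\qquad Q_s=w(Q_\alpha)\prod_{\gamma\in\Gamma}c_\gamma . \]

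\emph{Step 3: the directions.} Suppose that $\alpha'$ raises $Y_1$ to $Y_2$ in type U. If $f\in k[\overline{Y_2}]^{(B)}$ has weight $\lambda$, then $y\mapsto f(y\dot s_{\alpha'})$ restricts to a non-zero $B$-eigenfunction on $\overline{Y_1}$, of weight $s_{\alpha'}\lambda$. Hence $w^{-1}C$ lies in the weight cone of $\overline Y$. In split type T it follows that $w\theta$ and $w\theta'$ are positive on $C$. They are negative on $sC$, because $s_\alpha\theta=-\theta'$.

All the $\check\gamma$, and $\check\beta$, are positive on $C$. Fix a ray containing one of them, but not containing $w\theta$ or $w\theta'$. Consider the factors of $Q_s$ in this direction, and the largest value of the corresponding coordinate of $\mu$ at which one of them has a zero or a pole. Zeros lie on $|e^{\check\gamma}|=q$, and each is accompanied by a pole on $|e^{\check\gamma}|=1$, where the coordinate is larger. So only poles occur at the largest value, and $Q_s$ has a pole there.

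But $m(D)\ge0$ unless $s$ fixes $D$ pointwise. Hence the ray is that of $\check\sigma_s$, and the largest value is $0$. This proves the claim on directions, and also (1).

For (2), note that $v_\xi(c_\gamma)=0$. In split type T, the identity $\min(0,a)-\min(0,-a)=a$ gives
\[ v_\xi(Q_s)-v_{s\xi}(Q_s)=\pr{w\theta+w\theta'-\check\beta}{\xi}=0. \]

Finally, if the original $X$ has roots of type N, replace the two binomials of split type T by multiples $1-u^nx^{n\theta}$ lying in $\CC[\cA]$.
\end{proof}

\begin{remark}
If $s=s_\alpha$ with $(\oX,\alpha)$ of type T, then $M_s=(c/c_\alpha)S(\epsilon_\alpha N(\oX P_\alpha))$. So in this case we may take $Q_s=Q_\alpha$, with the same final replacement.
\end{remark}

\subsection{The whole little Weyl group}

\begin{lemma}\label{two}
If $m(D)\ne0$, then $D$ is the zero set of a binomial. Let $\eta\in C$, and let $D$ be a prime divisor defined by a binomial of direction $\theta$, with $\pr\theta\eta\ge0$.
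\begin{enumerate}
\item If $\pr\theta{w\eta}\ge0$, then $m(w^{-1}D)=m(D)$.
\item If $s$ is simple and $\pr\theta{w\eta}>0>\pr\theta{ws\eta}$, then $m(D)=m_s(w^{-1}D)$.
\item If $m(D)\neq0$, then a pair $(w,s)$ as in (2) exists, and $\theta$ vanishes nowhere on $W_XC$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{sum} for $\{1,s\}$, the lattices $\cL$ and $s\cL$ can differ only along zeros of $Q_s$ or $sQ_s$, or along divisors fixed pointwise by $s$. So $(w\cL)_D=(ws\cL)_D$, unless $D$ is defined by a binomial whose direction has strictly opposite signs at $w\eta$ and $ws\eta$.

The pairs $w\eta,ws\eta$ are the edges of the convex hull of $W_X\eta$. The vertices of a polytope in a closed half-space form a connected graph. Therefore $(w\cL)_D$ is constant on each of the sets $W^\pm=\{w:\pm\pr\theta{w\eta}\ge0\}$. This gives (1).

In (2), if $W_D=1$, then \eqref{sum} shows that $\cM_D$ and $(\cO\, wM_s)_D$ are both the sum of the two lattices. If $W_D\ne1$, its generator is $wsw^{-1}$, and both are generated by $(1+wsw^{-1})(w\cL)_D$. As $(w\cL)_D=\cL_D$, we get (2).

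If $W_D\neq1$, then $D$ is a component of the fixed locus of a reflection, and the remaining claims are clear. If $W_D=1$ and $m(D)\ne0$, the lattices $(w\cL)_D$ are not all equal. Then $D$ is defined by a binomial, some edge changes sign, and $W^+\cap W^-=\emptyset$ for every $\eta\in C$.
\end{proof}

So whenever $m(D)\neq0$, we can write $D=\{u_Dx^{\theta_D}=1\}$ uniquely with $\theta_D$ primitive and positive on $C$.

\section{The Cohen--Macaulay property}

We keep $X$ homogeneous. We say that $M$ is \emph{CM at} $\chi\in\TT$ if its localization at the image of $\chi$ in $\TT/W_X$ is maximal Cohen--Macaulay.

\subsection{Splitting the trace}

\begin{lemma}\label{split}
If $Q$ is a rational function with $QM\subset\cL$, then $\Tr Q\in\cO^{W_X}$, and $M$ is CM wherever $\Tr Q\ne0$. In particular, $M$ is CM at $\chi$ if $m(D)\le0$ for all $D\ni\chi$.
\end{lemma}

\begin{proof}
The composite $M\xrightarrow{Q}\cL\xrightarrow{\Tr}M$ is multiplication by $\Tr Q$. So $\Tr Q$ is integral over the normal ring $\cO^{W_X}$, and lies in it. Where it is invertible, $M$ is a direct summand of the free $\cO$-module $\cL$.

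For the last claim, choose $Q\in\cO$ with $QM\subset\cL$ which is non-zero at $\chi$ and zero at the other points of $W_X\chi$.
\end{proof}

\begin{proposition}\label{noT}
If every $Q_s$ can be chosen $s$-plain, for instance if $X$ has no root of type T, then $M$ is CM.
\end{proposition}

\begin{proof}
By Lemma \ref{two}, a divisor with $m(D)>0$ lies in a set $\pr{w\check\sigma_s}{\mu(\chi)}<0$, where $w\check\sigma_s$ is positive on $C$. Every $W_X$-orbit contains a point $\chi$ with $\mu(\chi)$ dominant. Lemma \ref{split} applies to this point.
\end{proof}

\subsection{Varieties without roots of type N}

\begin{proposition}\label{noN}
If $X$ is affine and has no root of type N, then $M$ is a direct summand of $\cL$, hence CM.
\end{proposition}

\begin{proof}
Put $Q=\prod_D(1-u_Dx^{\theta_D})^{m(D)}$. Since $\cL$ is free, $QM\subset\cL$. We show that $\Tr Q$ is a non-zero constant.

Let $s$ be simple. Write $Q=Q'Q''$, where $Q'$ collects the factors with $\theta_D$ negative on $sC$. By Lemma \ref{two}(1), $Q''$ is $s$-invariant. By Lemma \ref{two}(2), $Q_s=Q'F$, where $F$ is a product of binomials with directions positive on $C$ and negative on $sC$. For such a direction $\theta$ we have $\pr\theta{s\xi}<\pr\theta\xi$ whenever $\pr{\check\sigma_s}\xi>0$. Hence $v_{s\xi}(F)\le v_\xi(F)$, and Proposition \ref{rankone}(2) gives
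\[ v_{s\xi}(Q)\ge v_\xi(Q)\quad\text{if }\pr{\check\sigma_s}{\xi}>0. \]
For $\eta\in C$ we have $v_\eta(Q)=0$. By induction on the length, $v_{w\eta}(Q)\ge0$ for all $w$. So every exponent of the Laurent polynomial $\Tr Q$ is non-negative on $W_XC$. By \eqref{affine}, the convex hull of this open set contains $0$. Hence $\Tr Q$ is constant.

To see that it is not zero, let $J$ be integration against the invariant measure on $X(k)$. It is a linear form on $N(X)$ with $J\epsilon=J$. On $N(\oX)$ it is an eigenform for $\cO$, at the positive point $\chi_1\in\TT$ above $\delta^{-1/2}$. Small powers of absolute values of rational functions are locally integrable on $X(k)$. So the integrals defining $S$ converge near $\chi_1$: each $S(\phi)$ is regular there, and $J(S(\phi))=J(\phi)$.

The function $c$ is a unit at $\chi_1$, and $\chi_1$ has trivial stabilizer. It follows that $m(D)=0$ for all $D\ni\chi_1$, so $Q$ is a unit at $\chi_1$. Choose $\phi\in M$ with $J(\phi)\ne0$. Then $g=c^{-1}Q\phi\in N(\oX)$ has $J(g)\ne0$. So $\Tr(Q)\phi\doteq\epsilon g$ is not zero.
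\end{proof}

\subsection{The two mixed families}
We first show how to transport the CM property from infinity. Assume that $\cO=\CC[\cA]$, and let $f,\lambda$ be as in \S\ref{local}. Regard $\lambda$ as a cocharacter of $\TT$. Let $Q_\lambda$ be the product of all $W_\lambda$-translates of the $(1-u_Dx^{\theta_D})^{m(D)}$ with $m(D)>0$ and $\pr{\theta_D}\lambda>0$.

\begin{lemma}\label{infinity}
Suppose that, for every $\chi$, the module $M$ is CM at $\chi\lambda(z)$ for all small $z\in\CC^\times$. Then $M$ is CM wherever $Q_\lambda\ne0$.
\end{lemma}

\begin{proof}
Grade $\cO$ by $\deg x^\theta=\pr\theta\lambda$, and $N(X_f)$ by the valuation of $f$. Then $M_\lambda$ is graded, and elements of $E$ have Laurent expansions in homogeneous terms. By \cite[Proposition 4.5.2(2)]{Sa08}, the terms of $\phi\in M$ are the images of its restrictions to the sets $|f|=q^{-j}$. So they lie in $M_\lambda$.

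\emph{(a) $M_\lambda$ is an $\cO^{W_\lambda}$-module.} Let $\zeta=e^{\check\nu}$, where the cocharacter $\check\nu$ corresponds to a negative multiple of $\lambda$ under a $W$-invariant scalar product. It is central in $L$, so $\zeta^{\pm1}$ preserves $M_\lambda$. Also $\deg w\zeta>\deg\zeta$ for $w\notin W_\lambda$. Let $r\in\cO^{W_\lambda}$ and $g\in M_\lambda$ be homogeneous. By Corollary \ref{trace} and Lemma \ref{levi},
\[ \Tr^\lambda(\zeta^nr)\cdot\Tr^\lambda(c^\lambda\zeta^ng)\in M. \]
For $n\gg0$ the lowest term of this element is $\zeta^{2n}rg$. So $rg\in M_\lambda$.

\emph{(b) $Q_\lambda M\subset c^\lambda M_\lambda$.} Let $\phi\in M$. By (a), all terms of $Q_\lambda\phi/c^\lambda$ lie in $M_\lambda$. By the definition of $Q_\lambda$, this element has poles only along $\lambda(\CC^\times)$-stable divisors. So it has a homogeneous denominator, and only finitely many terms.

\emph{(c) $M_\lambda$ is CM.} Let $\chi'=\chi\lambda(z)$, with $z$ small. The stabilizer of $\chi'$ lies in $W_\lambda$, so $\TT/W_\lambda\to\TT/W_X$ is \'etale there. Both $Q_\lambda$ and $c^\lambda$ are units at $\chi'$. By (b) and Lemmas \ref{levi} and \ref{interp}, $M_\lambda$ and $\cO^{W_\lambda}M$ coincide at $\chi'$. The latter module is the \'etale base change of $M$, since that base change is torsion-free of rank $h$. So $M_\lambda$ is CM at $\chi'$. Being graded, it is CM at $\chi$ as well.

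Finally, let $Q_\lambda(\chi)\ne0$. Choose $a\in\cO^{W_\lambda}$ equal to $1$ on $W_\lambda\chi$ and to $0$ on the rest of $W_X\chi$. The composite
\[ M\xrightarrow{\ aQ_\lambda\ }c^\lambda M_\lambda\xrightarrow{\ \Tr^\lambda\ }M \]
is multiplication by a function which is non-zero at $\chi$. So $M$ is locally a summand of a CM module.
\end{proof}

\begin{proposition}\label{mixed}
Let $(G_0,\hat H)$ be a $k$-form of a pair in Proposition \ref{list}, with $G_0$ split. Let $H$ be the common kernel of the $k$-characters of $\hat H$. Let a split torus $T$ act on $X=H\backslash G_0$ through an isogeny onto $\hat H/H$. Then $M$ is CM for the group $G=T\times G_0$.
\end{proposition}

\begin{proof}
Here $W_X$ is the group of signed permutations of linear forms $y_1,\dots,y_n$, with $n=l$ in the symplectic case and $n=2$ in the orthogonal case. The simple transpositions are reflections in roots of type N. The last simple reflection is $s_\alpha$, where $\alpha$ is a simple root of $G$, $(\oX,\alpha)$ is of type T, and $\check\alpha=2y_n$. If this pair is non-split, then $Q_\alpha=c_\alpha$ is plain, and Proposition \ref{noT} applies.

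Suppose that it is split. The two $B$-stable divisors moved by $\alpha$ come from the two maximal parabolics containing $\hat H$. The normalizer of $\hat H$ exchanges them, so their valuations agree on the spherical roots. Thus $\theta=y_n+t$ and $\theta'=y_n-t$, with $t$ invariant under $W_X$. On $C$ we have $y_1>\dots>y_n>|t|$.

As $G_0$ is simply connected and $H$ has no $k$-characters, the first divisor has an equation $f$. Its weight $\lambda$ is orthogonal to the other simple roots, so $y_1=\dots=y_n=t=\frac12$ at $\lambda$, and $W_\lambda=S_n$.

Regard $y_i$ and $t$ as functions of $\chi$, through $\mu$. We have $uu'=q^{-1}$ in Lemma \ref{edge}. After adding a constant to $t$, Lemma \ref{two} shows that each $D$ with $m(D)>0$ lies in one of finitely many sets
\begin{equation}\label{hyp}
y_i\pm y_j=-a\quad(i<j,\ a>0),\qquad\quad y_i\pm t=-\tfrac12 ,
\end{equation}
and that $\theta_D$ is proportional to the linear form on the left.

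Move $\chi$ to $\chi\lambda(z)$, with $z\to0$. Then $t\to+\infty$, and the differences $y_i-t$ stay fixed. Change the signs of those $y_i$ which are less than $t$, and then arrange the coordinates in decreasing order. At this conjugate point, each linear form in \eqref{hyp} is non-negative or tends to $-\infty$. By Lemma \ref{split}, the hypothesis of Lemma \ref{infinity} holds.

Now take any $W_X$-orbit, and a point $\chi$ in it with $y_1\ge\dots\ge y_n\ge0$. Exchanging the roles of the two divisors if necessary, we may assume that $t\ge0$. The zeros of $Q_\lambda$ lie in the sets $y_i+y_j=-a$ and $y_i+t=-\frac12$. So $Q_\lambda(\chi)\ne0$, and $M$ is CM at $\chi$.
\end{proof}

\subsection{Proof of Theorem \ref{thmCM}}
By Corollary \ref{trace}, it remains to show that, for $H$ reductive, $M$ is a Cohen--Macaulay $\cH$-module of dimension $\rk X$. This property passes to direct summands, and is not affected by finite extensions of the ring.

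Let $G'\to G$ be a central isogeny. Then $M$ is the space of invariants of a finite quotient of $A(\fo)$ in the module for $G'$. So we may assume that $G$ is the product of a torus $T_0$ and a simply connected semisimple group. Each of the finitely many $G(k)$-orbits in $X(k)$ is the quotient by a finite group of an orbit in $(G_x^0\backslash G)(k)$. So we may also assume that $H$ is connected.

Let $\hat H$ be the identity component of the normalizer of $H$. By \S\ref{basic}, $\hat H/H$ is a split torus, and $\hat H$ has finite index in its normalizer. Write
\[ G=T_0\times\textstyle\prod G_i,\qquad \hat H=T_0\times\prod\hat H_i, \]
with indecomposable pairs $(G_i,\hat H_i)$. Let $H_i$ be the common kernel of the $k$-characters of $\hat H_i$. Put $T_i=\hat H_i/H_i$ and $X_i=H_i\backslash G_i$. Then $X$ is the quotient of $\tilde X=T_0\times\prod X_i$ by the split torus $T'=H/\prod H_i$.

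The groups $T_i(\fo)$ act on $E$ through finite quotients. Choose $n$ such that their $n$-th powers act trivially on $M$, and let $T_i$ act on $X_i$ through the $n$-th power map. Then $X_i$ is affine, homogeneous and spherical under $T_i\times G_i$. It has the same roots of types T and N as $\hat H_i\backslash G_i$. So $M_{X_i}$ is CM, by Propositions \ref{list}, \ref{noT}, \ref{noN} and \ref{mixed}. Hence $\tilde M=M_{T_0}\otimes\bigotimes M_{X_i}$ is CM.

By Hilbert's Theorem 90 and the choice of $n$, integration along the fibres identifies $M$ with the $T'(k)$-coinvariants of $\tilde M$. Let $\Gamma\subset T'(k)$ be the lattice of values of cocharacters at $\varpi^n$. It acts on $\tilde M$ through the Hecke algebra, and it permutes freely the basis of characteristic functions of orbits. So $\tilde M_\Gamma$ is the quotient of $\tilde M$ by a regular sequence of length $\dim T'$. It is therefore CM of dimension $\rk X$. Finally, $M$ is the summand of $\tilde M_\Gamma$ fixed by the compact group $T'(k)/\Gamma$. \qed

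\subsection{Multiplicities and an example}

\begin{proof}[Proof of Theorem \ref{thmmult}]
A maximal Cohen--Macaulay module over a regular local ring is free. The rank of $M$ is $h$ over $\cZ$, and $h\cdot(\mathcal N_W(\cA):W_X)$ over $\CC[\cB]$. This gives (1) and (2).

Part (3) does not use reductivity. A morphism to $\pi$ is determined by its restriction to $K$-invariants, which gives the inequality. By Frobenius reciprocity, $S$ defines a morphism from $C_c^\infty(X)$ to the representation induced from $E$. Let $V$ be its image, so that $V^K=M$. After clearing denominators, $V$ embeds in $h$ copies of the representation induced from $\CC[\cA]$ on $P(X)$.

Under the hypothesis of (3), the Artin--Rees lemma shows that $V/\fm V$ has finite length, and that all its constituents are isomorphic to $\pi$. Given a non-zero linear form on $M/\fm M$, divide $V/\fm V$ by the subrepresentation generated by the kernel of the form. The quotient has a line of $K$-invariants, so it is $\pi$. Thus every linear form comes from a morphism to $\pi$.
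\end{proof}

\begin{example}\label{counter}
Let $X=[U,U]\backslash\GL_3$ and $G=\Gm^2\times\GL_3$, where $(t_1,t_2)$ acts by left multiplication by $\operatorname{diag}(t_1,t_2,1)$. Consider the entries $g_{21},g_{31}$, the minors of the first two columns in rows $(2,3)$ and $(1,3)$, and the determinant. These are $B$-eigenfunctions, and their weights form a basis of the character lattice. So $X$ is spherical, $h=1$ and $\cA=A^*$. Both simple roots are of split type T, so $W_X=W$. Thus $\cB$ is smooth, and the generic multiplicity is one.

The divisors of the first four functions have valuations
\[ e_1-a,\qquad a-e_2,\qquad e_2-a',\qquad a'-e_3, \]
where $a,a'$ are central cocharacters which complete $e_1,e_2,e_3$ to a basis. Both poles of the Tate integral in Lemma \ref{edge} occur, as one sees when $\ell,\ell'$ are the coordinates of $\fo^2$. By Lemma \ref{two}, there are constants $u,u'$ such that $m>0$ on the divisors
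\[ x^{a-e_j}=u\quad(j=2,3),\qquad\quad x^{e_j-a'}=u'\quad(j=1,2). \]
Choose $\chi$ with $x^{e_1},x^{e_2},x^{e_3}$ in general position, $x^{a-e_1}=u$ and $x^{e_1-a'}=u'$. Every point of $W\chi$ lies on one of these divisors.

By Lemma \ref{interp}, $\cM_\chi=\sum_w(w\cL)_\chi$. If $M$ were cyclic at $\chi$, Nakayama's lemma would give $\cM_\chi=(w\cL)_\chi$ for some $w$, which we have just excluded. So, by Theorem \ref{thmmult}(3), the irreducible principal series with parameter $\chi$ has multiplicity at least two.
\end{example}

\section{Endomorphisms}

\subsection{Reduction to a cone}
We prove Theorem \ref{thmend}. By \cite[\S6.3]{Sa08} and (S3), the geometric endomorphisms embed in $\cZ$. So we must show that $M\subset E$ is stable under $\cZ$. We argue by induction on $\dim G$, and then on the number of $G$-orbits. The homogeneous case is Corollary \ref{trace}.

Otherwise, let $Z$ be a closed $G$-orbit, and put $X'=X\smallsetminus Z$. By \cite[Corollary 1.7, Theorem 2.1]{Kn91}, there is $f\in k[X]^{(B)}$ such that $X_f$ is the union of the $B$-orbits whose closure contains $Z$. This set is affine, and meets $Z$ in $\mathring Z$. Proposition \ref{onto}, applied to the rational orbits in $Z$, gives
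\[ M=M_{X'}+\epsilon N(X_f). \]
The first term is $\cZ$-stable by induction. If the parabolic $P$ attached to $f$ is proper, then $M_\lambda$ is $\CC[\cA]^{W_\lambda}$-stable by induction. The second term is then $\cZ$-stable by Lemma \ref{levi}. If $P=G$ and $X_f\ne X$, the induction hypothesis applies to $X_f$.

There remains the case $X=X_f$. Then $X$ is affine and $Z=\mathring Z$, so $G$ acts on $Z$ through a torus. A $B$-eigenfunction which does not vanish on $Z$ is a unit, and its weight is a character of $G$.

Let $\nu$ be an invariant valuation with centre $Z$, and let $\nu_0$ be its average over $W_X$. Then $\nu_0-\nu$ is a non-negative combination of the $\check\sigma_s$. So $\nu_0$ vanishes on the weights of units, and is positive on all other weights of $k[X]^{(B)}$. By \S\ref{basic}, a multiple of $\nu_0$ is a one-parameter group of $G$-automorphisms. It contracts $X$ onto $Z$, and defines an equivariant retraction $\rho:X\to Z$.

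\subsection{A maximum principle}
Let $z$ be the operator which translates supports towards $Z$ by the value of this one-parameter group at $\varpi$. It acts on $E$ by a monomial. For $\psi\in M_{X'}$, put $\bar\psi=\sum_{n\in\mathbb Z}z^n\psi$. The kernel of $\psi\mapsto\bar\psi$ is $(1-z)M_{X'}$. Moreover
\begin{equation}\label{cone}
(1-z)M=\{\psi\in M_{X'}:\ \bar\psi\text{ factors through }\rho\}.
\end{equation}
Indeed, if $\psi=(1-z)\phi$, then $\bar\psi=\phi\circ\rho$. Conversely, $\sum_{n\ge0}z^n\psi$ agrees with $\bar\psi$ near $Z$, so it extends to an element of $M$ if $\bar\psi$ factors through $\rho$.

Let $G_Z$ be the kernel of the action on $Z$. Since $h=1$, the group $G(k)$ has a dense orbit in $X(k)$, and $G_Z(k)$ is transitive on the intersection of this orbit with each fibre of $\rho$. So $\bar\psi$ factors through $\rho$ if and only if it is $G_Z(k)$-invariant.

This in turn holds if and only if $\bar\psi$ is fixed by the probability measures $\kappa_g\in\cH$ of the double cosets $KgK$, for $g\in G_Z(k)$. To see this, we may assume that $\bar\psi$ is real. It takes finitely many values. If it is fixed by all these averages, then the set where it is largest is stable under $G_Z(k)$. We remove this set and repeat.

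So the right side of \eqref{cone} consists of those $\psi$ with $(\kappa_g-1)\psi\in(1-z)M_{X'}$ for all $g\in G_Z(k)$. This is a $\cZ$-submodule of $M_{X'}$. Since $1-z$ is an invertible scalar on $E$, the module $M$ is $\cZ$-stable. This proves Theorem \ref{thmend}. \qed

\end{document}
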